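# Beyond the exponents 1/3 and 5/12 for automorphic forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Fourier coefficients of a cusp form for an arbitrary lattice in SL(2,ℝ) satisfy $a_n\ll n^{1/3-\delta}$, where $\delta>0$ is absolute. This improves the exponent of Good and of Bernstein–Reznikov. The same method improves the Iwaniec–Sarnak sup-norm exponent $5/12$ on arithmetic surfaces and the exponent $5/6$ for twisted horocycle integrals. It also gives a sub-Weyl bound for GL(2) $L$-functions of every level. The common ingredient is a bilinear exponential sum estimate for arbitrary well-spread sets, valid at any polynomial frequency.

## 1. Results

Let $G=\mathrm{SL}(2,\mathbb R)$, let $\Gamma\subset G$ be a lattice, and put $X=\Gamma\backslash G$ and $e(x)=e^{2\pi ix}$. Write
$$u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad \bar u(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}.$$
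In Theorems 1–4, $\delta>0$ is an absolute constant. It is effective but extremely small, and we have not tried to optimize it.

### Fourier coefficients

Suppose $u(1)\in\Gamma$. Consider a holomorphic cusp form of integral weight, or a Maass cusp form, with expansion
$$\sum_{n\ge1}a_nn^{(k-1)/2}e(nz)\qquad\text{or}\qquad\sum_{n\ne0}a_n\,y^{1/2}K_{ir}(2\pi|n|y)\,e(nx).$$
Hecke's bound is $a_n\ll|n|^{1/2}$. Sarnak suggested that $a_n\ll|n|^\varepsilon$ might hold even for non-arithmetic $\Gamma$ (see [BR, §0.7]).

For general lattices the best known exponent has been $1/3$. It is due to Good [G1] for holomorphic forms and, after work of Sarnak [S] and Petridis [P], to Bernstein and Reznikov [BR] for Maass forms. Flaminio, Forni and Tanis [FFT] reached the same exponent dynamically, and recorded as an open question whether it can be improved.

**Theorem 1.** *For every such lattice and cusp form, $a_n\ll|n|^{1/3-\delta}$.*

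### Sup norms

Let $\mathcal O$ be $M_2(\mathbb Z)$ or a maximal order in an indefinite quaternion division algebra over $\mathbb Q$, and let $\Gamma$ be its group of units of norm one. Let $\phi$ be an $L^2$-normalized Hecke–Maass cusp form on $\Gamma\backslash\mathbb H$ with eigenvalue $1/4+t^2$, $t\ge1$. Iwaniec and Sarnak [IS] proved $\|\phi\|_\infty\ll t^{5/12+\varepsilon}$. To our knowledge this exponent has not been improved since.

**Theorem 2.** $\|\phi\|_\infty\ll_\Gamma t^{5/12-\delta}$.

### Twisted horocycle integrals

Theorem 1 follows from the next result. For linear $\varphi$, the previous record was the exponent $-1/6$, up to a logarithm [FFT], following [V] and [TV].

**Theorem 3.** *Let $\Gamma$ be any lattice, $I$ a compact interval, and $\varphi$ a smooth real function near $I$ with $\varphi'\neq0$. Let $w$ be supported in $I$ with $\|w\|_{C^2}\le1$. Let $f\in C^4(X)$ have Lie derivatives of orders $0,\dots,4$ bounded by $1$. Then for $g_0\in G$ and $T\ge1$,*
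$$\mathcal I:=\int f\big(g_0u(s)a(1/T)\big)\,w(s)\,e(T\varphi(s))\,ds\ \ll_{\Gamma,I,\varphi}\ \|g_0\|^2\,T^{-1/6-\delta}.$$
*In particular, if $X$ is compact and $\lambda\ne0$ is a fixed real number, then $\int_0^Tf(xu(s))e^{i\lambda s}ds\ll T^{5/6-\delta}$ uniformly in $x\in X$.*

### L-functions

**Theorem 4.** *For every holomorphic or Maass cuspidal newform $F$, of any level and nebentypus, $L(\frac12+it,F)\ll_F(1+|t|)^{1/3-\delta}$.*

In this generality the best known exponent was the Weyl exponent $1/3$ [G2, BMN, Ag]. For level one, the preprint [HMSS] gives the much larger saving $1/174$. For holomorphic forms, [HMQ] gives a sub-Weyl bound for the Dirichlet polynomials of length at most $t^{1-\varepsilon}$.

### Method

In each problem, the old exponent comes from balancing a diagonal term against an off-diagonal sum that is estimated trivially. We write that sum as a bilinear form $\sum\alpha_p\beta_q\,e(N\Phi(p,q))$ over planar point sets. We know only that these sets are well spread at a scale far coarser than the wavelength $1/N$. Theorem 5 shows that this already forces cancellation, provided the matrix of mixed derivatives of $\Phi$ has large rank.

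The double use of Hölder's inequality in §2 comes from Vinogradov's method, and Lemma 6 replaces his mean value theorem. In §4 we cut a horocycle into pieces and move each piece by $G$, in the spirit of [BR] and of [BI, J, V]. The amplifier in §6 is that of [IS].

## 2. The bilinear estimate

For a finite complex measure $\mu$ on $\mathbb R^n$, put
$$E_\mu(\kappa)=(|\mu|\times|\mu|)\{(p,q):|p-q|\le\kappa\},\qquad \|\mu\|_\rho^2=\rho^{-n}E_\mu(\rho).$$
A *$d$-minor* of a function $\Phi(p,q)$ is a $d\times d$ minor of the matrix $(\partial_p^\alpha\partial_q^\beta\Phi)_{1\le|\alpha|,|\beta|\le d}$.

**Theorem 5.** *Let $n,A$ be positive integers, and put $\Delta=(3A)^n$, $d=2\Delta+3$, $J=2d^2$. There is $\eta_0=\eta_0(n,A)>0$ with the following property.*

*Let $N,H\ge1$, and let $W:\mathbb R^{2n}\to\mathbb C$ satisfy $|W|,|\nabla W|\le H$. Suppose that, at every point within $1/H$ of $\operatorname{supp}W$,*

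- *$\Phi$ is real and smooth, with derivatives of orders $1,\dots,J+1$ bounded by $H$;*
- *some $d$-minor of $\Phi$ has absolute value at least $1/H$.*

*Then, for $\mu,\nu$ supported in a bounded set $\Omega\subset\mathbb R^n$ and $\rho=N^{-1/A}$,*
$$\iint W(p,q)\,e(N\Phi(p,q))\,d\mu(p)\,d\nu(q)\ll_{n,A,\Omega}H^2N^{-\eta_0}\|\mu\|_\rho\|\nu\|_\rho .$$

Some rank hypothesis is necessary: there is no cancellation for $\Phi=pq$ with $p,q\in N^{-1/2}\mathbb Z$.

### 2.1. A mean value estimate

Let $\mathcal P$ be the space of real polynomials on $\mathbb R^n$ of degree at most $J$ with zero constant term. Put
$$k=J\dim\mathcal P+1,\qquad K=2kJ.$$
Let $R\ge2$ be an integer with $R^{3AJ}\asymp N$.

A *grid cube* is a cube $Q=c+[0,\ell)^n$ with $\ell=R^{-j}$ and $c\in\ell\mathbb Z^n$. It determines coordinates
$$\ell^{|\alpha|}\partial^\alpha\xi(c)/\alpha!\qquad(1\le|\alpha|\le J)$$
on $\mathcal P$. Let $\|\xi\|_Q$ be the maximum norm in these coordinates. A *$Q$-cell* is a half-open unit lattice cube in these coordinates.

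Put $Q_0=[0,1)^n$. A probability measure on $Q_0$ is *balanced* if it gives equal mass to all grid cubes of side $R^{-2J}$ in $Q_0$.

**Lemma 6.** *If $m$ is balanced and $|\theta|\le1$, then*
$$\sum_{\mathcal C}\ \sup_{\xi\in\mathcal C}\Big|\int\theta(p)\,e(\xi(p))\,dm(p)\Big|^K\ll N^{\Delta},$$
*where $\mathcal C$ runs over the $Q_0$-cells in a region $\|\xi\|_{Q_0}\ll N$.*

The point is that the exponent $\Delta$ does not grow with the degree $J$.

*Proof.* For a grid cube $Q\subset Q_0$ of side at least $R^{-J}$, let $m_Q$ be the normalized restriction of $m$, and put $F_Q(\xi)=\int\theta\,e(\xi)\,dm_Q$.

*One scale.* Let $Q$ have side $\ell\ge R^{1-J}$, let $Q'\subset Q$ be a grid cube of side $\ell/R$, and let $\mathcal C'$ be a $Q'$-cell. We claim that
$$\sum_{Q\text{-cells }\mathcal C\text{ meeting }\mathcal C'}\ \sup_{\mathcal C}|F_Q|^{2k}\ll1.\tag{1}$$
Choose one point $\xi_i$ in each of these cells. Each difference $\xi=\xi_i-\xi_{i'}$ has $\|\xi\|_Q\ll R^J$. On a grid cube of side $R^{-2J}$ in $Q$, it therefore varies by $O(R^JR^{-2J}/\ell)=O(1/R)$. Since $m$ is balanced,
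$$\int e(\xi)\,dm_Q=\ell^{-n}\int_Qe(\xi(p))\,dp+O(1/R)\ll(1+\|\xi\|_Q)^{-1/J}.$$
The last step uses van der Corput's bound for polynomial phases [SW, Proposition 2.1].

In any Hilbert space one has the Bessel–Bombieri inequality
$$\sum_i|\langle v,v_i\rangle|^2\le\|v\|^2\max_i\sum_{i'}|\langle v_i,v_{i'}\rangle|.$$
Apply it in $L^2(m_Q^{\otimes k})$ with $v=\theta^{\otimes k}$ and $v_i=e(-\xi_i)^{\otimes k}$. It gives
$$\sum_i|F_Q(\xi_i)|^{2k}\ll\max_i\sum_{i'}(1+\|\xi_i-\xi_{i'}\|_Q)^{-k/J}\ll1,$$
because $k/J>\dim\mathcal P$. This proves (1).

*All scales.* Choose uniformly at random a chain of grid cubes $Q_0\supset Q_1\supset\dots\supset Q_J$, where $Q_j$ has side $R^{-j}$. Each $F_{Q_j}$ is the average of the possible $F_{Q_{j+1}}$. By Jensen's inequality,
$$|F_{Q_j}|^{2k(J-j)}\le|F_{Q_j}|^{2k}\ \mathbb E_{Q_{j+1}}|F_{Q_{j+1}}|^{2k(J-j-1)}.$$
Iterating, we get
$$|F_{Q_0}|^K\le\mathbb E\prod_{j<J}|F_{Q_j}|^{2k}.\tag{2}$$

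Fix a chain, and a set $\Xi$ with one point in each $Q_0$-cell. Put
$$\Sigma_j=\sup_{Q_j\text{-cells }\mathcal C}\ \sum_{\xi\in\Xi\cap\mathcal C}\ \prod_{i<j}|F_{Q_i}(\xi)|^{2k}.$$
Then $\Sigma_0=1$, and (1) gives $\Sigma_{j+1}\ll\Sigma_j$ for $j<J$. Hence $\Sigma_J\ll1$.

The number of $Q_J$-cells needed to cover the region $\|\xi\|_{Q_0}\ll N$ is
$$\ll\prod_{1\le|\alpha|\le J}\big(1+NR^{-J|\alpha|}\big)\ll N^\Delta,$$
since the factors with $|\alpha|\ge3A$ are bounded. Summing (2) over the points of $\Xi$ in this region proves the lemma. ∎

### 2.2. Proof of Theorem 5

Put $\eta_0=1/(3K^2)$ and $Z=N^{\eta_0}$. Normalize $\|\mu\|_\rho=\|\nu\|_\rho=1$. By Cauchy–Schwarz both measures have total variation $O(1)$. We may therefore assume that $N$ is large and $H\le Z$. Set
$$R=\lfloor N^{1/(3AJ)}\rfloor,\qquad r=R^{-3A}\asymp N^{-1/J},\qquad\rho_1=rR^{-2J}\ge\rho .$$

*Reduction to balanced measures.* Cauchy–Schwarz gives $\sum_Q|\mu|(Q)^2\ll\rho_1^n$, where $Q$ runs over the grid cubes of side $\rho_1$. So the cubes with $|\mu|(Q)>Z\rho_1^n$ carry total mass $O(1/Z)$. Delete them, and do the same for $\nu$. This costs $O(H/Z)$.

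Now restrict $\mu$ to a grid cube of side $r$, and rescale that cube to $Q_0$. The result has the form $Zr^n\theta_1m_1$, with $m_1$ balanced and $|\theta_1|\le1$. To see this, add positive mass to $|\mu|$ until every cube of side $\rho_1$ has mass exactly $Z\rho_1^n$. The same applies to $\nu$.

*Reduction to a polynomial phase.* On each product of two cubes of side $r$ that meets $\operatorname{supp}W$, replace $W$ by its value at the corner and $\Phi$ by its Taylor polynomial of degree $J$ there. The total error is $O(Hr+H^2Nr^{J+1})=O(H^2r)$.

Absorb the terms depending on only one of $p,q$ into $\theta_1,\theta_2$. It remains to bound
$$S=\iint\theta_1(p)\theta_2(q)\,e(P(p,q))\,dm_1(p)\,dm_2(q),\qquad P=\sum_{\alpha,\beta\ne0}b_{\alpha\beta}\,p^\alpha q^\beta .$$
Here $b_{\alpha\beta}=Nr^{|\alpha|+|\beta|}\partial_p^\alpha\partial_q^\beta\Phi/(\alpha!\beta!)$ for $|\alpha|+|\beta|\le J$. Thus $|b_{\alpha\beta}|\le N$, and some $d\times d$ submatrix $B$ satisfies
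$$|\det B|\gg N^dr^{2d^2}/H\gg N^{d-2}.$$

*Hölder's inequality.* Let $q_1,\dots,q_K$ be independent with law $m_2$, and put $\xi_{\mathbf q}=\sum_iP(\cdot,q_i)\in\mathcal P$. For a suitable function $\theta$ of modulus one,
$$|S|^K\le\int\theta(p)\Big(\int\theta_2(q)e(P(p,q))\,dm_2(q)\Big)^Kdm_1(p)\le\mathbb E\,\Big|\int\theta\,e(\xi_{\mathbf q})\,dm_1\Big|.$$
A second application of Hölder's inequality, followed by Lemma 6, gives
$$|S|^{K^2}\ll N^\Delta\max_{Q_0\text{-cells }\mathcal C}\Pr(\xi_{\mathbf q}\in\mathcal C).$$

A random vector $\mathbf v\in\mathbb R^d$ lies in a given unit cube with probability $\ll\int_{[-1,1]^d}|\mathbb E\,e(y\cdot\mathbf v)|\,dy$. This is Esseen's inequality, proved by majorizing the cube with a Fejér kernel. Apply it to the coefficients of $\xi_{\mathbf q}$ indexed by the rows $\alpha$ of $B$:
$$\Pr(\xi_{\mathbf q}\in\mathcal C)\ll\int_{[-1,1]^d}\Big|\int e(\zeta_y)\,dm_2\Big|^Kdy,\qquad\zeta_y(q)=\sum_{\alpha}y_\alpha\sum_\beta b_{\alpha\beta}q^\beta .$$
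We have $\|\zeta_y\|_{Q_0}\ll N$. The set of $y$ for which $\zeta_y$ lies in a given cell has volume at most $1/|\det B|$. By Lemma 6 again, the integral is $\ll N^\Delta/|\det B|$. Hence
$$|S|^{K^2}\ll N^{2\Delta-d+2}=N^{-1}.$$
Summing over the $O(r^{-2n})$ pairs of cubes, the original integral is
$$\ll H/Z+H^2r+HZ^2N^{-1/K^2}\ll H^2N^{-\eta_0}.\qquad∎$$

## 3. Two kernels

From now on Theorem 5 is used in dimension $2$ with $A=100$, so $d$, $J$ and $\eta_0$ are absolute. We apply it to two kernels $\mathcal K_N$ on $\Omega\times\Omega$.

**(a)** Let $\Omega\subset(0,\infty)^2$ be a compact rectangle, and let $\chi\in C_c^\infty((0,1))$. Put
$$\psi_p(x)=\frac{p_1^2}{x+p_2},\qquad\mathcal K_N(p,q)=\int\chi(x)\,e\big(N(\psi_q(x)-\psi_p(x))\big)\,dx.$$

**(b)** Fix an even function $b\ge0$ in $C_c^\infty((-\frac12,\frac12))$ with integral $1$. Put
$$\hat b(r)=\int b(\sigma)e^{ir\sigma}d\sigma,\qquad h_t(r)=\big(\hat b(r-t)+\hat b(r+t)\big)^2.$$
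Then $h_t\ge0$ on $\mathbb R\cup i\mathbb R$, and $h_t(t)\gg1$ for large $t$. Its inverse Selberg transform
$$k_t(\sigma)=\frac1{2\pi}\int_0^\infty h_t(r)\,P_{-1/2+ir}(\cosh\sigma)\,r\tanh(\pi r)\,dr$$
vanishes for $\sigma\ge1$. Let $\chi\in C_c^\infty(\mathbb H)$, and let $\Omega\subset\mathbb H$ be a compact set containing the hyperbolic $1$-neighbourhood of $\operatorname{supp}\chi$. With $N=t$, put
$$\mathcal K_N(p,q)=t^{-1}\chi(p)\,k_t(\operatorname{dist}(p,q)).$$

Fix a smooth function $\omega$ on $\mathbb R^2$, equal to $1$ on the unit disc and supported in the disc of radius $2$. Put $\omega_H(p,q)=\omega(H(p-q))$.

**Lemma 7.** *Both kernels satisfy*
$$\mathcal K_N(p,q)\ll(1+N|p-q|)^{-1/2}.\tag{3}$$
*Moreover, there is an absolute $C\ge1$ such that, for $1\le H\le N$,*
$$(1-\omega_H)\mathcal K_N=N^{-1/2}\sum_\pm W_\pm\,e(\pm N\Phi)+O(H^C/N),\tag{4}$$
*where $W_\pm$ and $\Phi$ satisfy the hypotheses of Theorem 5 with $O(H^C)$ in place of $H$. In case* (a),
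$$\Phi=-\frac{(p_1-q_1)^2}{p_2-q_2},\qquad\text{and }|p_2-q_2|\gg1/H\text{ on }\operatorname{supp}W_\pm .$$

*Proof.* (a) Put $\Psi=\psi_q-\psi_p$. On $[0,1]$, the derivative $\Psi'$ is a smooth positive function of size $\asymp1$ times the linear function
$$\ell(x)=p_1(x+q_2)-q_1(x+p_2),$$
and $|\ell|+|\ell'|\asymp|p-q|$. So $|\Psi'|+|\Psi''|\gg|p-q|$, while every derivative of $\Psi$ is $O(|p-q|)$. Van der Corput's lemma gives (3).

If $\ell$ has no zero in $[0,1]$, then $|\ell|\gg|p-q|$ on $\operatorname{supp}\chi$, and $\mathcal K_N\ll(N|p-q|)^{-1}$.

Otherwise, for $p\ne q$, let $x_*$ be the zero and put $c=p_1/(x_*+p_2)=q_1/(x_*+q_2)\asymp1$. Then $p_1-q_1=c(p_2-q_2)$, so both differences have size $\asymp|p-q|$. Also $\Psi(x_*)=c(q_1-p_1)=\Phi(p,q)$. Stationary phase gives
$$\mathcal K_N=\frac{e(\pm\frac18)\chi(x_*)}{|N\Psi''(x_*)|^{1/2}}\,e(N\Phi)+O\big((N|p-q|)^{-1}\big).$$
Multiply by $1-\omega_H$, and by a cutoff equal to $1$ on $\Omega\times\Omega$. This yields (4) with the required derivative bounds.

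It remains to find a minor. Near the support,
$$\Big|\det\big(\partial_{p_2}^i\partial_{q_2}^j\Phi\big)_{1\le i,j\le d}\Big|=\det\big((i+j)!\big)\,\frac{|p_1-q_1|^{2d}}{|p_2-q_2|^{d(d+2)}}\gg1,$$
because $((i+j)!)$ is the Gram matrix of $x,\dots,x^d$ in $L^2(\mathbb R_+,e^{-x}dx)$.

(b) For bounded $\sigma>0$ we have the classical estimates $|P_{-1/2+ir}(\cosh\sigma)|\le1$ and
$$P_{-1/2+ir}(\cosh\sigma)=\Big(\frac2{\pi r\sinh\sigma}\Big)^{1/2}\cos\Big(r\sigma-\frac\pi4\Big)+O\big((r\sigma)^{-3/2}\big).$$
They give $k_t\ll t$ and, for a constant $c$,
$$k_t(\sigma)=c\,t^{1/2}\frac{(b*b)(\sigma)}{(\sinh\sigma)^{1/2}}\cos\Big(t\sigma-\frac\pi4\Big)+O(t^{-1/2}\sigma^{-3/2}).$$
This proves (3), and (4) with $\Phi=\operatorname{dist}/2\pi$, apart from the condition on minors.

Let $1/H\ll\operatorname{dist}(p,q)\ll1$. Choose $o$ so that $opq$ is an isosceles triangle with a right angle at $o$. Parametrize the rays $op$ and $oq$ by $\log\cosh\operatorname{dist}(o,\cdot)$, and call the two parameters $x$ and $y$. At $p$ and $q$, these parametrizations have derivatives $\ll H^{O(1)}$ up to order $d$.

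By the hyperbolic Pythagorean theorem, the distance between the points with parameters $x$ and $y$ is $F(x+y)$, where $F(s)=\operatorname{arccosh}e^s$. Now
$$F'(s)=(1-e^{-2s})^{-1/2}=\sum_{l\ge0}c_le^{-2ls},\qquad c_l>0.$$
Hence
$$\big((-1)^{i+j-1}F^{(i+j)}(s)\big)_{1\le i,j\le d}=\sum_{l\ge1}\frac{c_le^{-2ls}}{2l}\big((2l)^{i}(2l)^{j}\big)_{i,j}.$$
Every term is positive semidefinite, and by Vandermonde the first $d$ terms already have a sum with determinant $\gg1$. So $|\det(\partial_x^i\partial_y^j\Phi)|\gg1$.

By the chain rule, the last matrix is obtained from $(\partial_p^\alpha\partial_q^\beta\Phi)_{1\le|\alpha|,|\beta|\le d}$ by multiplying on both sides by matrices with entries $\ll H^{O(1)}$. The Cauchy–Binet formula now gives a $d$-minor of size $\gg H^{-O(1)}$. ∎

Write $\mathcal K_N[\mu]=\iint\mathcal K_N(p,q)\,d\mu(p)\,d\bar\mu(q)$. By (3),
$$(\omega_H\mathcal K_N)[\mu]\ll\sum_{\kappa}(N\kappa)^{-1/2}E_\mu(\kappa),\tag{5}$$
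where $\kappa$ runs over the numbers $2^j/N\le4/H$ with $j\ge0$.

**Proposition 8.** *There is an absolute $\eta\in(0,\frac12)$ such that the following holds for both kernels. Let $(\mu_g)_{g\in X}$ be a measurable family of measures on $\Omega$ with*
$$\int_XE_{\mu_g}(\kappa)\,dg\ll U+V\big(\kappa^2+N^{-1/60}\kappa^{1/2}\big)\qquad(0<\kappa\le1).$$
*Then*
$$\int_X|\mathcal K_N[\mu_g]|\,dg\ll U+VN^{-1/2-\eta}.$$

*Proof.* We may assume $N$ is large. Take $H=N^{\eta_0/(4C)}$. By (5), the kernel $\omega_H\mathcal K_N$ contributes
$$\ll U+VN^{-1/2}\big(H^{-3/2}+N^{-1/60}\log N\big).$$
By (4) and Theorem 5 with $\rho=N^{-1/100}$, the rest contributes
$$\ll N^{-1/2-\eta_0/2}\int_X\|\mu_g\|_\rho^2\,dg\ll N^{-1/2-\eta_0/2}\big(UN^{1/50}+V\big).\qquad∎$$

## 4. Proof of Theorems 3 and 1

By complex conjugation we may assume that $\varphi'>0$ on a compact interval $I'$ containing $I$ in its interior. Let $T$ be large, and write $T=MN$ with $N^{1/2}\le M\le N$.

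For $s\in\mathbb R$ and $v,z>0$, put
$$h=h(s,v,z)=u(s)\,a(v/M)\begin{pmatrix}0&-1\\1&0\end{pmatrix}u(z),\qquad\text{so that}\quad h\cdot x=s-\frac v{M(x+z)} .$$
Equivalently, $h=u(\sigma)a(\tau/M)\bar u(1/z)$, where $\sigma=h\cdot0$ and $\tau=v/z^2$. With a fixed normalization, Haar measure is
$$dh=Mv^{-2}\,ds\,dv\,dz=M\tau^{-2}z^{-2}\,d\sigma\,d\tau\,dz.$$

**Step 1: thickening.** There are $\beta_0,\beta_1\in C_c^2(\mathbb R)$ such that $F(0)=\int(F\beta_0+F^{(4)}\beta_1)$ for all $F\in C^4(\mathbb R)$. Indeed, take for $\beta_1$ a smooth truncation of $x_+^3/6$. Apply this to the function of $\log\tau$ obtained by replacing $a(1/T)$ with $a(\tau/T)$ in $\mathcal I$. It then suffices to bound
$$\mathcal I'=\iint f\big(g_0u(\sigma)a(\tau/T)\big)\,w(\sigma)\beta(\tau)\,e(T\varphi(\sigma))\,d\sigma\,d\tau$$
for a fixed $\beta\in C_c^2((0,\infty))$, where $f$ now denotes the original function or its fourth derivative along $a(\cdot)$.

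We also need this new $f$ to be Lipschitz, so we use one derivative less. Integrating by parts once in the second term replaces the fourth derivative by the third, and $\beta_1$ by $-\beta_1'$. The function $\beta_1'$ has bounded second derivative in the sense of distributions. So in $\mathcal I'$ we may assume that $\|f\|_{C^1}\ll1$, and that $\beta$ is compactly supported in $(0,\infty)$ with two bounded derivatives.

Fix $\chi\ge0$ in $C_c^\infty((0,1))$ with integral $1$, and put $\Theta(h)=w(\sigma)\beta(\tau)\chi(z-2)\tau^2z^2$, extended by zero to $G$. Since $ha(1/N)=u(\sigma)a(\tau/T)\bar u(1/(zN))$,
$$\mathcal I'=\frac1M\int_Gf\big(g_0ha(1/N)\big)\,\Theta(h)\,e(T\varphi(h\cdot0))\,dh+O(1/N).$$
Replace $h$ by $hu(x)$, average against $\chi(x)$, and fold the integral onto $X$:
$$\mathcal I'=\frac1M\int\chi(x)\int_Xf\big(gu(x)a(1/N)\big)\sum_{h\in g_0^{-1}\Gamma g}\Theta(hu(x))\,e(T\varphi(h\cdot x))\,dg\,dx+O(1/N).$$
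Only elements of
$$\mathcal H=\{h(s,v,z):s\in I',\ v\in[c_1^{-1},c_1],\ z\in[1,3]\}$$
contribute, where $c_1$ is a constant. This set has volume $\asymp M$.

**Step 2: approximating the phase.** By Taylor's theorem,
$$\varphi(s+y)=\varphi(s)+\frac{\varphi'(s)\,y}{1-y\varphi''(s)/(2\varphi'(s))}+O(y^3).$$
Take $y=-v/(M(x+z))$. For $h\in\mathcal H$ and $x\in[0,1]$ we get
$$T\varphi(h\cdot x)=T\varphi(s)-N\psi_{p(h)}(x)+O(T/M^3),\qquad p(h)=\Big(\sqrt{v\varphi'(s)},\ z+\frac{v\varphi''(s)}{2M\varphi'(s)}\Big).$$
The error bound also holds for the first two $x$-derivatives, and $T/M^3\le1$. The points $p(h)$ lie in a fixed compact rectangle $\Omega\subset(0,\infty)^2$.

Thus $\Theta(hu(x))\,e(T\varphi(h\cdot x)+N\psi_{p(h)}(x))$ is bounded together with two $x$-derivatives. Multiply it by a cutoff in $C_c^\infty((0,1))$ equal to $1$ on $\operatorname{supp}\chi$, and expand it in a Fourier series. This gives $\sum_j(1+j^2)^{-1}c_j(h)e(jx)$ with $c_j(h)\ll1$. By Cauchy–Schwarz in $(x,g)$,
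$$|\mathcal I'|^2\ll N^{-2}+M^{-2}\sup_j\int_X\mathcal K_N[\mu_g]\,dg,\qquad\mu_g=\sum_{h\in\mathcal H\cap g_0^{-1}\Gamma g}c_j(h)\,\delta_{p(h)},\tag{6}$$
where $\mathcal K_N$ is kernel (a).

**Step 3: counting close pairs.** Let $\kappa\ll1$. Let $\mathcal E(\kappa)$ be the integral over $g\in X$ of the number of pairs $h,h'\in\mathcal H\cap g_0^{-1}\Gamma g$ with $|p(h)-p(h')|\le\kappa$. Then $\int_XE_{\mu_g}(\kappa)\,dg\ll\mathcal E(\kappa)$. By unfolding,
$$\mathcal E(\kappa)=\sum_{\gamma\in g_0^{-1}\Gamma g_0}\mathcal V_\gamma,\qquad\mathcal V_\gamma=\operatorname{vol}\{h\in\mathcal H:\gamma h\in\mathcal H,\ |p(\gamma h)-p(h)|\le\kappa\}.$$

Let $(c,d)$ be the bottom row of $\gamma$, and suppose $\gamma h(s,v,z)=h(s',v',z')$. Then $cs+d>0$, and
$$s'=\gamma\cdot s,\qquad v'=\frac v{(cs+d)^2},\qquad z'=z-\frac{cv}{M(cs+d)},$$
$$\gamma=u(s')\begin{pmatrix}(cs+d)^{-1}&0\\c&cs+d\end{pmatrix}u(-s).$$
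If $h$ contributes to $\mathcal V_\gamma$, then $cs+d\asymp1$ and $|z-z'|\le\kappa+O(1/M)$. So $\mathcal V_\gamma\ne0$ implies
$$|c|\ll1+\kappa M,\qquad\|\gamma\|\ll1+|c|.\tag{7}$$

We always have $\mathcal V_\gamma\ll M$. Suppose that $|c|$ exceeds a large constant. The conditions $s,\gamma\cdot s\in I'$ and $c_1^{-1}\le cs+d\le c_1$ define an interval of $s$. On it, the function
$$\log\frac{p_1(\gamma h)}{p_1(h)}=\frac12\log\frac{\varphi'(\gamma\cdot s)}{\varphi'(s)}-\log(cs+d)$$
has derivative of size $\asymp|c|$. Its value must be $O(\kappa)$, so
$$\mathcal V_\gamma\ll M\kappa/|c|.\tag{8}$$

By volume packing, $\Gamma$ has $O(R^2)$ elements of norm at most $R$. Hence $g_0^{-1}\Gamma g_0$ has $O(\|g_0\|^4R^2)$ such elements. Summing over dyadic ranges of $|c|$ gives
$$\mathcal E(\kappa)\ll\|g_0\|^4(M+M^2\kappa^2).$$

**Step 4: conclusion.** By (6) and Proposition 8,
$$|\mathcal I'|^2\ll\|g_0\|^4\big(M^{-1}+N^{-1/2-\eta}\big).$$
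Take $M=N^{1/2+\eta}$. Then $M=T^{1/3+2\delta}$ with $\delta=2\eta/(9+6\eta)$. This proves the main assertion of Theorem 3.

For the last assertion, decompose $1_{[0,T]}$ into smooth bumps of lengths $T'=2^j\le T$, with $O(1)$ bumps of each length, and a bounded remainder supported within $O(1)$ of the endpoints. For a bump starting at $s_0$, write
$$xu(s_0+T's)=\big(xu(s_0)a(T')\big)\,u(s)\,a(1/T').$$
Since $X$ is compact, the new base point has a bounded representative $g_0$. So the bump contributes $O(T'^{\,5/6-\delta})$. ∎

**Proof of Theorem 1.** The cusp form lifts to a function $f_0$ on $X$ all of whose Lie derivatives are bounded. It satisfies
$$f_0(u(x)a(y))=\sum_{n\ne0}a_n|n|^{-1/2}\,\mathcal W(ny)\,e(nx),\tag{9}$$
where $\mathcal W(y)$ is $y^{k/2}e^{-2\pi y}1_{y>0}$ or $|y|^{1/2}K_{ir}(2\pi|y|)$.

Let $n>0$; negative $n$ are treated in the same way. Fix $y_0>0$ with $\mathcal W(y_0)\ne0$, and fix $w\in C_c^\infty(\mathbb R)$ with $\sum_{j\in\mathbb Z}w(s+j)=1$. Then
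$$a_nn^{-1/2}\,\mathcal W(y_0)=\int f_0\big(u(s)a(y_0/n)\big)\,w(s)\,e(-ns)\,ds .$$
Apply Theorem 3 with $g_0=1$, $T=n/y_0$ and $\varphi(s)=-y_0s$. ∎

## 5. Proof of Theorem 4

In this section $\delta$ is the constant of Theorem 3, and $\Gamma\subset\mathrm{SL}(2,\mathbb Z)$ is the group $\Gamma_1$ of the level of $F$. Let $t$ be large, and put $T=t/2\pi$.

By the approximate functional equation [IK, Theorem 5.3 and Proposition 5.4] and complex conjugation, it suffices to prove the following for $F$ and for its dual. If $n_0\le T^{1+\varepsilon}$, and $V$ is supported in $[1,2]$ with bounded derivatives, then
$$\Sigma=\sum_na_nn^{-1/2+it}V(n/n_0)\ll T^{1/3-\delta'}$$
for an absolute $\delta'>0$. The Rankin–Selberg bound $\sum_{n\le x}|a_n|^2\ll x$ gives the trivial estimate $\Sigma\ll n_0^{1/2}$.

**Reduction to a horocycle integral.** Let $f_0$ be the lift of $F$, expanded as in (9) with its Whittaker function $\mathcal W$. Choose $y_0$ such that $\mathcal W\ne0$ on $[y_0,2y_0]$. Let $\vartheta$ be the Schwartz function with $\int\vartheta(x)e(xy)\,dx=V(y)/\mathcal W(y_0y)$, and put
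$$f(g)=\int f_0\big(gu(x)a(y_0)\big)\,\vartheta(x)\,dx.$$
Then $\|f\|_{C^4}\ll1$, and $f$ satisfies (9) with $V$ in place of $\mathcal W$.

Put $Y=T/n_0$. Form the integral $\mathcal I$ with $g_0=a(Y)$, $\varphi(s)=-\log s$, and a fixed $w\in C_c^\infty((0,\infty))$ equal to $1/s$ near $[\frac12,1]$. Stationary phase at $s=n_0/n$ gives
$$\mathcal I=\sum_na_nn^{-1/2}V(n/n_0)\Big(e(T+\tfrac18)\,T^{-1/2}(n/n_0)^{it}+O(T^{-3/2})\Big).$$
Hence $\Sigma\ll T^{1/2}|\mathcal I|+1$.

Let $M=T^{1/3+\varepsilon_1}$ and $N=T/M$, where $0<\varepsilon_1\le1/20$ will be chosen below. If $Y\le T^{\delta/2}$, Theorem 3 gives $\Sigma\ll T^{1/3-\delta/2}$. If $Y\ge M$, the trivial estimate gives $\Sigma\ll T^{1/3-\varepsilon_1/2}$.

**The range $T^{\delta/2}\le Y\le M$.** Conjugate so that $\varphi=\log s$, and return to (6). The elements of $g_0^{-1}\Gamma g_0$ have the form $\left(\begin{smallmatrix}a&b/Y\\cY&d\end{smallmatrix}\right)$ with integers $a,b,c,d$.

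There are $O(R^2)$ of them with $|c|Y\asymp R$ and norm $O(R)$. Indeed, there are $O(R/Y)$ choices of $c\neq0$ and $O(R)$ choices of $d$, and then $O(Y)$ choices of $a\equiv d^{-1}\pmod c$. The contributing elements with $c=0$ are the $u(j/Y)$ with $|j|\ll\kappa Y$, because $p_1(h)=\sqrt{v/s}$. So (7) and (8) give
$$\mathcal E(\kappa)\ll M(1+\kappa Y)+M^2\kappa^2\ll M+M^2\kappa.\tag{10}$$

Let $H$ be a small power of $T$. By (5) and (10), the kernel $\omega_H\mathcal K_N$ and the error term in (4) together contribute
$$\ll M+M^2(NH)^{-1/2}+H^CM^2/N$$
to $\int_X\mathcal K_N[\mu_g]\,dg$.

To treat the main term of (4), split $\mathcal H\cap g_0^{-1}\Gamma g$ into progressions under left multiplication by $u(1/Y)$. On each progression $v$ and $z$ are constant, and $s$ runs over the $\asymp Y$ points of a coset of $Y^{-1}\mathbb Z$ in $I'$.

Take two progressions, with parameters $(s,v,z)$ and $(s',v',z')$. They contribute only if $|z-z'|\gg1/H$. In that case
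$$\Phi=-\frac{(\sqrt{v/s}-\sqrt{v'/s'})^2}{z-z'}+O(H^2/M),$$
and the error bound also holds for each derivative in $s,s'$. Hence $|\partial_s^l\partial_{s'}\Phi|\asymp_l|z-z'|^{-1}$ for each fixed $l\ge1$.

Apply Cauchy–Schwarz with $s$ outside. For $s_1'\ne s_2'$ we obtain a sum over $s=s_0+j/Y$, with a weight of size and variation $\ll H^{O(1)}$, and with phase $\pm N(\Phi(s,s_1')-\Phi(s,s_2'))$. The $l$-th derivative of this phase in $j$ has size $\asymp_l\mathcal FY^{-l}$, where
$$\mathcal F=N\frac{|s_1'-s_2'|}{|z-z'|},\qquad Y^{1/2}\ll\mathcal F\ll Y^{2/\delta}.$$
For such a phase and any fixed $l\ge2$, van der Corput's estimate [GK, Theorem 2.9] bounds the unweighted sum over any subinterval by
$$\ll Y(\mathcal FY^{-l})^{1/(2^l-2)}+Y/\mathcal F .$$
Take $l>4/\delta$ and sum by parts. The pair of progressions then contributes $\ll N^{-1/2}H^{O(1)}Y^{2-c_2}$, where $c_2>0$ is absolute.

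By (10) with $\kappa\asymp1$, the number of pairs of progressions has integral $\ll M^2/Y^2$ over $X$. So the main term of (4) contributes $\ll M^2N^{-1/2}H^{O(1)}Y^{-c_2}$.

Taking $H$ to be a sufficiently small power of $T$, we conclude that
$$|\mathcal I|^2\ll M^{-1}+N^{-1/2}T^{-c_3}=T^{-1/3}\big(T^{-\varepsilon_1}+T^{\varepsilon_1/2-c_3}\big),$$
where $c_3>0$ is absolute and independent of $\varepsilon_1$. Choose $\varepsilon_1=\min(c_3,1/20)$. ∎

## 6. Proof of Theorem 2

Embed $\mathcal O$ in $M_2(\mathbb R)$. For $n$ prime to the discriminant, let $\mathcal O(n)$ be the set of elements of determinant $n$, and put
$$T_nf(z)=n^{-1/2}\sum_{\gamma\in\Gamma\backslash\mathcal O(n)}f(\gamma z).$$
These operators are self-adjoint and satisfy $T_mT_n=\sum_{l\mid(m,n)}T_{mn/l^2}$.

On the orthogonal complement of the constants in $L^2(\Gamma\backslash\mathbb H)$, we have $\|T_n\|\ll n^{1/8}$. This follows from the Kim–Sarnak bound $n^{7/64+\varepsilon}$ [KS], the Jacquet–Langlands correspondence, and the divisor bound for Eisenstein series.

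Let $t$ be large, and let $z=x+iy$ lie in a fixed compact fundamental domain, or in the standard one when $\mathcal O=M_2(\mathbb Z)$. In the latter case the Fourier expansion gives
$$\phi(z)\ll t^\varepsilon\big((t/y)^{1/2}+t^{1/6}\big)$$
(see [Te, §3]). This is $O(t^{2/5+\varepsilon})$ for $y\ge t^{1/5}$. So in both cases we may assume $1\ll y\le t^{1/5}$.

### 6.1. Counting

Let $\mathcal N(n,\kappa)=\#\{\gamma\in\mathcal O(n):\operatorname{dist}(z,\gamma z)\le\kappa\}$.

**Lemma 9.** *For $0<\kappa\ll1$,*
$$\mathcal N(n,\kappa)\ll n^\varepsilon\big(1+n\kappa^2+n^{31/32}\kappa^{1/2}+n^{5/8}y\kappa\big).$$

*Proof.* We measure matrices after conjugation by $u(x)a(y)$, which moves $z$ to $i$. An element being counted then has the form
$$\begin{pmatrix}\alpha_1+\beta_1&\alpha_2+\beta_2\\-\alpha_2+\beta_2&\alpha_1-\beta_1\end{pmatrix},\qquad|\alpha|^2-|\beta|^2=n,\quad|\beta|\ll\kappa\sqrt n.\tag{11}$$

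Any ball of radius $\sigma\ll1$ contains $O(1+y\sigma)$ points of the conjugated order. This is clear in the compact case. For $M_2(\mathbb Z)$, choose $c,a,d,b$ in turn in the conjugated matrix
$$\begin{pmatrix}a-cx&(b+(a-d)x-cx^2)/y\\cy&d+cx\end{pmatrix}.$$
The same order of choices, together with (11), gives $\mathcal N(1,\kappa)\ll1+y\kappa$.

*A spectral bound.* Let $P$ be the sum of the $\Gamma$-translates of the indicator function of the disc of radius $2\kappa$ about $z$. Then
$$\kappa^2\mathcal N(n,\kappa)\ll n^{1/2}\langle T_nP,P\rangle,\qquad\langle P,1\rangle\ll\kappa^2,\qquad\|P\|_2^2\ll\kappa^2(1+y\kappa).$$
Therefore
$$\mathcal N(n,\kappa)\ll n^{1+\varepsilon}\kappa^2+n^{5/8}(1+y\kappa).\tag{12}$$
This proves the lemma for $\kappa\ge n^{-1/2}$.

*A commutator bound* (compare [BL]). Let $\kappa\le n^{-1/2}$. A non-elliptic element has $\alpha_1^2\ge n$ in (11), so it lies within $O(\kappa\sqrt n)$ of a scalar matrix $\pm\sqrt n$. There are $O(1+y\kappa\sqrt n)$ such elements.

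Suppose that some counted element $\gamma_0$ is elliptic. Put $\iota=2\gamma_0-\operatorname{tr}\gamma_0$, so that $\iota^2=-D$ with $0<D\le4n$. The quaternion algebra is the direct sum of the imaginary quadratic field $E=\mathbb Q(\iota)$ and the plane $E^\perp$ of elements anticommuting with $\iota$. The determinant is negative definite on $E^\perp$. Thus nonzero points of $\mathcal O\cap E^\perp$ have $|\det|\ge1$, and hence size $\gg1$.

For a counted $\gamma$, the commutator $\gamma_0\gamma-\gamma\gamma_0$ lies in $\mathcal O\cap E^\perp$, and by (11) it has size $O(n\kappa)$. So it takes $O((1+n\kappa)^2)$ values. Each value determines the $E^\perp$-component of $\gamma$, and hence the norm of its $E$-component $\gamma_E$. Now $2D\gamma_E=D\gamma-\iota\gamma\iota$ is an algebraic integer of $E$ with a prescribed norm of size $\ll n^{O(1)}$. This leaves $O(n^\varepsilon)$ choices. Therefore
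$$\mathcal N(n,\kappa)\ll n^\varepsilon(1+n\kappa)^2+y\kappa\sqrt n.\tag{13}$$

The lemma follows from (12) and (13), since
$$\min\big((n\kappa)^2,n^{5/8}\big)\le(n\kappa)^{1/2}n^{15/32}=n^{31/32}\kappa^{1/2}.\qquad∎$$

### 6.2. Amplification

Let $L=t^{1/6+\eta/3}$, with $\eta$ from Proposition 8. Let $\mathcal A$ consist of the primes $\ell\in[L,2L]$ and their squares. Write $T_n\phi=\lambda(n)\phi$ and $x_n=\operatorname{sgn}\lambda(n)$. The relation $\lambda(\ell)^2-\lambda(\ell^2)=1$ gives $|\lambda(\ell)|+|\lambda(\ell^2)|\ge1$.

Choose coset representatives, and define measures on $\mathbb H$ by
$$\mu_0=\sum_{n\in\mathcal A}x_nn^{-1/2}\sum_{\gamma\in\Gamma\backslash\mathcal O(n)}\delta_{\gamma z},\qquad\tilde\mu=\sum_{\gamma\in\Gamma}\gamma_*\mu_0 .$$
Then $\int\phi\,d\mu_0=\phi(z)\sum_{n\in\mathcal A}|\lambda(n)|$. Since $h_t\ge0$ on the spectrum, the pre-trace formula gives
$$\Big(\frac L{\log L}\Big)^2|\phi(z)|^2\ll\mathcal Q:=\iint k_t(\operatorname{dist}(p,q))\,d\mu_0(p)\,d\tilde\mu(q).$$

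In kernel (b), normalize $\chi$ so that $\int_G\chi(g^{-1}p)\,dg=1$ for all $p\in\mathbb H$. For $g\in X$, let $\mu_g$ be the restriction of $(g^{-1})_*\tilde\mu$ to $\Omega$. By unfolding,
$$\mathcal Q=t\int_X\mathcal K_t[\mu_g]\,dg .$$

Euclidean and hyperbolic distances are comparable on $\Omega$. So the same unfolding, with each $x_n$ replaced by $1$, and the Hecke relations give
$$\int_XE_{\mu_g}(\kappa)\,dg\ll\sum_{m,n\in\mathcal A}\ \sum_{l\mid(m,n)}\Big(\frac{mn}{l^2}\Big)^{-1/2}\mathcal N\Big(\frac{mn}{l^2},O(\kappa)\Big).$$
There are $O(L^2)$ triples $(m,n,l)$, each with $mn/l^2\ll L^4$, and the sum of $(mn/l^2)^{-1/2}$ over them is $O(L)$. By Lemma 9, the right side is
$$\ll L^\varepsilon\big(L+L^4\kappa^2+L^{31/8}\kappa^{1/2}+L^{5/2}y\kappa\big)\ll L^{1+\varepsilon}+L^{4+\varepsilon}\big(\kappa^2+t^{-1/60}\kappa^{1/2}\big).$$
Here we used $y\le L^{6/5}$ and $L\ge t^{1/6}$.

Proposition 8 now gives $\mathcal Q\ll L^\varepsilon(tL+t^{1/2-\eta}L^4)$. Hence
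$$|\phi(z)|^2\ll t^\varepsilon\Big(\frac tL+t^{1/2-\eta}L^2\Big)\ll t^{5/6-\eta/3+\varepsilon}.\qquad∎$$
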